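\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cO}{\mathcal O}
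\newcommand{\cP}{\mathcal P}
\newcommand{\rU}{\mathrm U}
\newcommand{\U}{\mathbf U}
\newcommand{\Ui}{\mathbf U^\imath}
\newcommand{\Y}{\mathbf Y}
\newcommand{\Yi}{\mathbf Y^\imath}
\newcommand{\hU}{\widehat{\mathbf U}}
\newcommand{\hUi}{\widehat{\mathbf U}^\imath}
\newcommand{\hY}{\widehat{\mathbf Y}}
\newcommand{\hYi}{\widehat{\mathbf Y}^\imath}
\newcommand{\h}{\hbar}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Completions of affine $\imath$quantum groups]{Completions of affine $\imath$quantum groups\\ and twisted Yangians of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an affine $\imath$quantum group, completed at a fixed point of the underlying involution of the spectral line, is isomorphic to the graded completion of a twisted Yangian. This holds for every affine Satake diagram, untwisted or twisted, and the isomorphism respects the coideal structures up to a Drinfeld twist. Passing to associated graded algebras extends the degeneration theorem of Lu and Zhang to all types, including type AIII$_{2n}$ and the types which are not quasi-split. We also determine the completion at any finite stable set of points. It follows that every representation of finite rank over $\C[[\h]]$ comes from a tensor product of two twisted Yangians and finitely many Yangians.
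\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Drinfeld observed that the Yangian of a simple Lie algebra $\g$ is an associated graded algebra of the quantum loop algebra \cite{Dr87}; a proof is given in \cite{GM12}. Gautam and Toledano Laredo \cite{GTL13} proved the stronger statement that the two algebras become isomorphic after completion. Unlike the degeneration, such an isomorphism carries representations of one algebra to representations of the other.

For symmetric pairs, the corresponding algebras are the affine $\imath$quantum groups \cite{Ko14} and the twisted Yangians \cite{Ma02,BR17}. Degenerations were obtained in the R-matrix presentation for types AI and AII in \cite{CG15}; see also \cite{CGM14} for the reflection algebras of type AIII. In Drinfeld type presentations they were obtained for split types by Lu, Wang and Zhang \cite{LWZ25}, and for the quasi-split types AIII$_{2n-1}$, DII$_n$, EII$_6$ by Lu and Zhang \cite[Thm.~A]{LZ24}. The last two proofs verify current relations one at a time, and type AIII$_{2n}$ was left out of \cite[Thm.~A]{LZ24} for this reason.

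The Yangian side has since been clarified. The algebras of \cite{LWZ25,LZ24} were embedded into Yangians as coideal subalgebras in \cite{Lu25,HL26}. Lu \cite{Lu26} classified, for every involution of $\g$, the \emph{homogeneous} coideal subalgebras of the Yangian which quantize the twisted current algebra. To our knowledge, a degeneration theorem for general symmetric pairs has not been available, and an isomorphism of completions has not been established for these algebras in any type.

\subsection{Goal}
We aim to prove the analogue of the Gautam--Toledano Laredo isomorphism for all affine symmetric pairs, without using a presentation of either coideal subalgebra.

Let $\fL$ be the untwisted or twisted loop algebra of $\g$, and let $\U$ be its Drinfeld--Jimbo quantization over $\C[[\h]]$. An affine Satake diagram gives an involution $\omega$ of $\fL$ and a right coideal subalgebra $\Ui\subset\U$ quantizing $\rU(\fL^\omega)$; see Definition~\ref{def:Ui}. The involution acts on the spectral line $\C^\times$ with two fixed points $p_\pm$. At a fixed point $p$ it induces an involution $\theta_p$ of $\g$, possibly the identity. Let $\Yi(\g,\theta_p)$ be the associated twisted Yangian over $\C[\h]$.

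\subsection{Isomorphism of completions}
For a nonempty finite set $S\subset\C^\times$, put $\g_S=\g^{\oplus S}$. We filter $\U$ by the powers of the kernel of the map $\U\to\rU(\g_S)$ which sets $\h=0$ and evaluates at $S$. We give $\Ui$ the induced filtration, and write $\hU_S$, $\hUi_S$ for the completions. A hat on a graded algebra denotes its completion with respect to the grading.

\begin{mainthm}[Corollary~\ref{cor:onepoint}]\label{th:A}
Let $\Ui$ be an affine $\imath$quantum group of any type, and let $p\in\{p_+,p_-\}$. Then there is an isomorphism of filtered $\C[[\h]]$-algebras
\[
\hUi_{\{p\}}\cong\hYi(\g,\theta_p).
\]
In particular, $\gr\Ui\cong\Yi(\g,\theta_p)$.
\end{mainthm}

In type AIII$_{2n}$, the last assertion supplies the degeneration missing from \cite{LZ24}. The filtration in \cite{LZ24} is defined differently, by means of current generators. Corollary~\ref{cor:K} shows that Theorem~\ref{th:A} holds for that filtration too.

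Theorem~\ref{th:A} is the one-point case of a result which also accounts for the coproducts. If $S$ is $\omega$-stable and contains exactly $m$ orbits of size two, put
\begin{equation}\label{eq:YS}
\Yi_S=\bigotimes_{p\in S\cap\{p_\pm\}}\Yi(\g,\theta_p)\ \otimes\ \Y(\g)^{\otimes m}.
\end{equation}
This is a right coideal subalgebra of the Yangian $\Y(\g_S)$; see Section~\ref{sec:tY}.

\begin{mainthm}[Theorem~\ref{thm:main}]\label{th:B}
Let $S$ be finite, nonempty and $\omega$-stable. There are a filtered algebra isomorphism $\Phi:\hU_S\to\hY(\g_S)$, an embedding $\iota:\hYi_S\to\hY(\g_S)$ of filtered comodule algebras, and a Drinfeld twist $T$ of $\hY(\g_S)$ such that
\[
\Phi(\hUi_S)=\iota(\hYi_S),\qquad
(\Phi\otimes\Phi)\Delta(u)=T\,\Delta(\Phi(u))\,T^{-1},\qquad
T\in\iota(\hYi_S)\otimes\hY(\g_S).
\]
\end{mainthm}

\subsection{Cohomological approach}
The proof has three parts. We first show that a filtered deformation of the Yangian is a twist of the Yangian. Next we show that $\gr\Ui$ is flat with the expected classical limit. Finally we gauge the twist until its first tensor factor lies in $\hUi_S$. In each part, the obstructions lie in an isotypic component of the homology of a nilpotent part of an affine Lie algebra. These components vanish by the theorem of Garland and Lepowsky \cite{GL76}.

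Several ingredients are borrowed. The use of coalgebra cohomology goes back to Drinfeld \cite{Dr90}, and it was applied to symmetric pairs of finite type in \cite{DNTY23}. The normalization of degree one generators follows the proof of the uniqueness of Yangians \cite{Dr85,GWX25}. Lemma~\ref{lem:prim} and Proposition~\ref{prop:strict} adapt the relative primitive elements and the spectral and central translations of \cite{Lu26}. For untwisted $\U$ and a single point, the algebra isomorphism in Theorem~\ref{thm:hopf} is due to \cite{GTL13}, and a related tensor equivalence is proved in \cite{GTL17}. The main new steps are Propositions~\ref{prop:gauge} and~\ref{prop:degen}.

\subsection{Application}
Theorem~\ref{thm:rep} shows that every $\Ui$-module which is free of finite rank over $\C[[\h]]$ extends to some $\hUi_S$. It identifies the category of such modules for a given $S\supset\{p_\pm\}$ with a category of $\Yi_S$-modules. In the other direction, each finite-dimensional simple module of a twisted Yangian at $\h=1$ yields a simple module of the same dimension for the affine $\imath$quantum group over $\C((\h))$.

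Our isomorphisms are constructed by successive approximation. We do not obtain closed formulas on current generators, and we do not address convergence for numerical values of $\h$.

\subsection{Organization}
Section~\ref{sec:pre} collects facts on twisted current algebras and twisted Yangians. Section~\ref{sec:coh} contains two cohomological lemmas, which are used in Section~\ref{sec:rigid} to prove the rigidity results. Theorems~\ref{th:A} and~\ref{th:B} are proved in Section~\ref{sec:affine}, and the applications in Section~\ref{sec:app}.

\section{Twisted current algebras and twisted Yangians}\label{sec:pre}

In Sections~\ref{sec:pre}--\ref{sec:rigid}, $\g$ is a \emph{semisimple} complex Lie algebra with a nondegenerate invariant symmetric form $(\cdot,\cdot)$ and Casimir tensor $\Omega$. We fix an isometric automorphism $\theta$ of $\g$ with $\theta^2=\id$.

\subsection{Graded and filtered modules}\label{sec:filt}
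A bar denotes reduction modulo $\h$. A submodule $A\subset M$ is \emph{saturated} if $A\cap\h M=\h A$. Graded $\C[\h]$-modules are nonnegatively graded, with $\deg\h=1$. Such a module is free if it is torsion-free. By induction on the degree, a graded map into a free module is bijective as soon as it is bijective modulo $\h$.

A \emph{filtered module} is a $\C[[\h]]$-module with submodules $M=F^0\supset F^1\supset\cdots$ such that $\h F^n\subset F^{n+1}$. The image of $v\in F^n$ in $\gr_nM=F^n/F^{n+1}$ is its \emph{symbol} in degree $n$. We call $M$ \emph{flat} if $\gr M$ is torsion-free, that is, if $\h v\in F^{n+1}$ implies $v\in F^n$. Complete modules are assumed separated. For graded $G$ we put $\widehat G=\prod_nG_n$. Lifting a homogeneous basis identifies a complete flat module $M$ with $\widehat{\gr M}$.

Tensor products are taken over $\C[\h]$ or $\C[[\h]]$, and are completed when the factors are complete. Let $M,M'$ be complete and flat, and let $A\subset M$ be any closed submodule with the induced filtration. Expanding along a basis of $M'$ gives
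\begin{equation}\label{eq:grtensor}
\gr(A\otimes M')=\gr A\otimes\gr M'\subset\gr M\otimes \gr M'.
\end{equation}
In a bialgebra we write $\nabla(u)=\Delta(u)-u\otimes1-1\otimes u$.

\subsection{Homology of twisted current algebras}
Let $\g=\fk\oplus\fp$ be the decomposition into the $(\pm1)$-eigenspaces of $\theta$. Let $\fz$ be the center of $\fk$, and let $\g^\circ$ be the sum of the simple ideals of $\g$ contained in $\fk$. Set
\[
\fa=\g[z],\qquad \fb=\fk[z^2]\oplus z\fp[z^2],\qquad \fn=\fb\cap z\g[z],\qquad V=\fp z\oplus\g^\circ z^2.
\]
Thus $\fb=\fk\ltimes\fn$ is the fixed point subalgebra of $\check\theta:xz^n\mapsto\theta(x)(-z)^n$. Since $\fk$ is reductive in $\g$, it acts semisimply on every locally finite $\g$-module.

The pair $(\g,\theta)$ is a direct sum of \emph{irreducible factors} of three kinds: (I) a simple algebra with $\theta\ne\id$; (II) a simple algebra with $\theta=\id$; (III) two simple algebras exchanged by $\theta$.

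\begin{lem}\label{lem:GL}
The following statements hold.
\begin{enumerate}
\item The Lie algebra $\fn$ is generated by $V$, and $V\cong H_1(\fn)$. We have $\Hom_\fk(\g^\circ,\fp)=0$. Every $\fk$-endomorphism of $\fp\oplus\g^\circ$ is the restriction of $a+\ad\zeta$ for some $a\in\End_\g(\g)$ and $\zeta\in\fz$.
\item For $m>0$ we have $H_m(\fn)^\fk=0$ and $H_m(z\g[z])^\g=0$.
\item We have $\Hom_\g(\g,H_2(z\g[z]))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a factor of kind (I) or (III), we have $[\fp,\fp]=\fk$ and $[\fk,\fp]=\fp$. Moreover, $\fp$ is either a simple $\fk$-module, or a sum of two simple modules on which an element of $\fz$ acts by $1$ and $-1$. For a factor of kind (II), we have $\fn=z^2\g[z^2]$. Distinct factors contribute nonisomorphic $\fk$-modules to $V$. The assertions follow from these standard facts.

(2) By the K\"unneth formula we may assume that the pair is irreducible. In kinds (II) and (III), $\fn$ is isomorphic to the positive part of an untwisted current algebra. So in every case, by \cite[Thms.~8.5, 8.6]{Ka90}, $\fn$ is the nilradical of a standard parabolic subalgebra of an affine Kac--Moody algebra. The Levi factor is $\fk$, up to the central element and the derivation.

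The Garland--Lepowsky theorem \cite{GL76} states that $H_m(\fn)$ is the sum of the simple modules over the Levi factor with lowest weights $\rho-w\rho$, where $w$ runs over the minimal coset representatives of length $m$. If such a summand is $\fk$-trivial, then $\rho-w\rho=k\delta_0$, where $\delta_0$ is the basic imaginary root. Now $(w\rho,w\rho)=(\rho,\rho)$ gives $k(\rho,\delta_0)=0$. Hence $k=0$ and $w=1$.

(3) First let $\g$ be simple, with highest root $\vartheta$ and untwisted affine Cartan matrix $(c_{ij})$. The representatives of length two are the $s_0s_i$ with $c_{0i}<0$. They give the lowest weights $\alpha_i-(1-c_{0i})\vartheta$. Such a weight equals $-\vartheta$ only if $c_{0i}=-1$ and $\alpha_i=\vartheta$. The latter forces $\g=\mathfrak{sl}_2$, where $c_{0i}=-2$. For semisimple $\g$, the K\"unneth formula adds only tensor products of two distinct simple ideals, and these do not occur in $\g$.
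\end{proof}

\subsection{Yangians and twisted Yangians}\label{sec:tY}
The Lie algebra $\fa$ carries the cobracket
\begin{equation}\label{eq:delta}
\delta(x)=\Big[x(z_1)\otimes1+1\otimes x(z_2),\frac{\Omega}{z_1-z_2}\Big].
\end{equation}
Under the residue pairing, $\delta$ is dual, up to sign, to the bracket of $z^{-1}\g[z^{-1}]$. A \emph{homogeneous quantization} of $\fa$ is a graded bialgebra $G$, free over $\C[\h]$, such that $\overline G=\rU(\fa)$ and $\h^{-1}(\Delta-\Delta^{\mathrm{op}})$ induces $\delta$.

The Yangian $\Y=\Y(\g)$ is a homogeneous quantization of $\fa$ \cite{Dr85}. It is generated by $\g\subset\Y_0$ and a $\g$-equivariant lift $J:\g\to\Y_1$ of $x\mapsto xz$, and
\begin{equation}\label{eq:J}
\nabla(x)=0,\qquad\nabla J(x)=\tfrac\h2[x\otimes1,\Omega]\qquad(x\in\g).
\end{equation}
For $a\in\End_\g(\g)[[\h]]$, the \emph{spectral translation} $\sigma_a:x\mapsto x$, $J(x)\mapsto J(x)+\h a(x)$ is a filtered bialgebra automorphism of $\hY$.

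\begin{dfn}[cf.~\cite{LWW25,Lu26}]\label{def:tY}
A \emph{twisted Yangian of type} $(\g,\theta)$ is a saturated graded subalgebra $B\subset\Y$ such that $\Delta(B)\subset B\otimes\Y$ and $\overline B=\rU(\fb)$.
\end{dfn}

Let $\Omega_\fk$ and $C_\fk$ be the Casimir tensor and the Casimir element of $\fk$. For $y\in\fp$, the $\fk\otimes\fp$-component of $[y\otimes1+1\otimes y,\Omega]=0$, together with \eqref{eq:J}, gives
\begin{equation}\label{eq:b}
\nabla b(y)=-\h[1\otimes y,\Omega_\fk],\qquad\text{where}\quad b(y)=J(y)-\tfrac\h4[y,C_\fk].
\end{equation}

For simple $\g$, twisted Yangians exist for every $\theta$ and are unique up to graded algebra isomorphism \cite[Thms.~A, B]{Lu26}. We write $\Yi(\g,\theta)$ for any one of them. If $\theta\neq\id$, one may take the algebra of \cite{Ma02,BR17} generated by $\fk$ and $b(\fp)$. In split and quasi-split types, one may take the algebra given by the Drinfeld type presentation of \cite{LWZ25,LZ24}, by \cite[Thm.~B]{Lu25} and \cite[Thm.~3.4]{HL26}. (Type $G_2$ is also settled in \cite{HL26}.)

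For a factor $\g_1\oplus\g_1$ of kind (III), let $\varsigma$ be the algebra automorphism of $\Y(\g_1)$ which fixes $x$ and negates $J(x)$. It reverses the coproduct. Hence $u\mapsto u_{(2)}\otimes\varsigma(u_{(1)})$ embeds $\Y(\g_1)$ as a right coideal subalgebra of $\Y(\g_1\oplus\g_1)$, and the image is a twisted Yangian.

From now on, $\Yi$ denotes a tensor product of twisted Yangians of the irreducible factors of $(\g,\theta)$. It is a twisted Yangian of type $(\g,\theta)$.

We need only the following information about defining relations. Let $(B,\fs,\fm,W)$ be either $(\Y,\g,z\g[z],\g z)$ or $(\Yi,\fk,\fn,V)$. A graded $\fs$-equivariant lift $W\to B$ defines a graded homomorphism
\[
\pi:\cP=\rU(\fs\ltimes\Lie(W))[\h]\longrightarrow B,
\]
where $\Lie(W)$ is the free Lie algebra on $W$.

\begin{lem}\label{lem:pres}
The map $\pi$ is onto. Its kernel is generated by a graded $\fs$-submodule $R\cong H_2(\fm)$ such that $\overline R\subset\Lie(W)$.
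\end{lem}

\begin{proof}
The map $\pi$ is onto modulo $\h$, hence onto. By Hopf's formula, the kernel of $\Lie(W)\to\fm$ is generated as an ideal by a graded $\fs$-submodule $R_0\cong H_2(\fm)$. We have $\pi(R_0)\subset\h B$. By semisimplicity there is an equivariant map $w:R_0\to\cP$ of degree $-1$ with $\pi(r)=\h\pi(w(r))$. Put $R=\{r-\h w(r)\mid r\in R_0\}$. Then $\cP/(R)\to B$ is bijective modulo $\h$, hence bijective.
\end{proof}

\section{Coalgebra cohomology}\label{sec:coh}

In this section, we deduce from Lemma~\ref{lem:GL} the two vanishing statements on which the later arguments rest. We treat two cases together:
\begin{enumerate}
\item[(a)] $G$ is any homogeneous quantization of $\fa$, $B=\C[\h]$, and $(\fl,\fs,\fm)=(0,\g,z\g[z])$;
\item[(b)] $G=\Y$, $B$ is any twisted Yangian of type $(\g,\theta)$, and $(\fl,\fs,\fm)=(\fb,\fk,\fn)$.
\end{enumerate}
In both cases $\overline B=\rU(\fl)$, and $z\mapsto z^{-1}$ identifies the annihilator $\fl^\perp\subset z^{-1}\g[z^{-1}]$ with $\fm$.

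\subsection{The cobar complex}
Let $C^n(B)=B\otimes G^{\otimes n}$, with tensor factors numbered $0,\dots,n$. The differential is
\[
dc=\sum_{i=0}^n(-1)^i\Delta_i(c)+(-1)^{n+1}c\otimes1,
\]
where $\Delta_i$ is the coproduct applied to the $i$-th factor. The adjoint action of $\fs$ is semisimple and commutes with $d$.

The same formula defines a complex $C(G)\supset C(B)$. Applying the counit to the $0$-th factor shows that $C(G)$ is exact in positive degrees, and that its $0$-cocycles are the scalars.

The cohomology modulo $\h$ is well known:
\begin{equation}\label{eq:HKR}
H^n(\overline{C(B)})\cong\Lambda^n(\fa/\fl),\qquad[1\otimes x_1\otimes\cdots\otimes x_n]\mapsto x_1\wedge\cdots\wedge x_n.
\end{equation}
Indeed, symmetrization identifies the coalgebra $\rU(\fa)$ with $\mathrm S(\fl)\otimes\mathrm S(\fa/\fl)$, and $\rU(\fl)$ with $\mathrm S(\fl)$. The K\"unneth formula then reduces \eqref{eq:HKR} to the case $\fl=\fa$, just discussed, and the case $\fl=0$, which is \cite[Prop.~2.2]{Dr90}.

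We record one consequence; cf.~\cite[Lem.~2.1]{Lu26}:
\begin{equation}\label{eq:relprim}
u\in\rU(\fa),\quad\nabla u\in\rU(\fl)\otimes\rU(\fa)\quad\Longrightarrow\quad u\in\rU(\fl)+\fa.
\end{equation}
To see this, note that $du=\nabla u+1\otimes u$ is a $1$-cocycle of $\overline{C(B)}$. So $du=du'+1\otimes x$ with $u'\in\rU(\fl)$ and $x\in\fa$. Then $d(u-u'-x)=0$, and $u-u'-x$ is a scalar.

\begin{lem}\label{lem:cobar}
Let $n\geq1$, and let $W$ be a finite-dimensional semisimple $\fs$-module such that $\Hom_\fs(W^*,H_n(\fm))=0$. Let $c$ be a homogeneous $n$-cocycle of $\Hom_\fs(W,C(B))$. Then $\h c$ is a coboundary. If $\bar c$ is a coboundary, then so is $c$.
\end{lem}

\begin{proof}
Let $\partial[\bar e]=[\overline{\h^{-1}de}]$ be the Bockstein operator on \eqref{eq:HKR}. If $\tilde x\in G$ lifts $x\in\fa$, then $e=\overline{\h^{-1}\nabla\tilde x}$ is a cocycle with $e-e_{21}=\delta(x)$. Hence $e$ is cohomologous to $\frac12\delta(x)$. Applying $d$ to $1\otimes\tilde x_1\otimes\cdots\otimes\tilde x_n$, we find that $\partial$ is the derivation of $\Lambda(\fa/\fl)$ induced by $-\frac12\delta$. This is a nonzero multiple of the Chevalley--Eilenberg differential of $\fl^\perp\cong\fm$. So $\partial$ is exact at $\Hom_\fs(W,\Lambda^n(\fa/\fl))$.

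We prove the first assertion by induction on the internal degree of $c$; it is vacuous in negative degrees. Since $dc=0$, we have $\partial[\bar c]=0$. By exactness,
\[
c=\h^{-1}de+de'+\h c'
\]
for homogeneous equivariant cochains $e,e',c'$ with $de$ divisible by $\h$. The cochain $c'$ is a cocycle of smaller degree, so $\h c'$ is a coboundary. Hence so is $\h c$.

If $\bar c$ is a coboundary, we can take $e=0$. Then $c=de'+\h c'$ is a coboundary.
\end{proof}

\subsection{Relative primitive elements}
Set
\[
N=\C[\h]\otimes_\C\big(\fp\oplus J(\g^\circ)\big)\subset\Y.
\]
This is a graded $\fk$-submodule with $N^\fk=0$. Its intersection with any twisted Yangian of type $(\g,\theta)$ is zero, as one sees modulo $\h$.

\begin{lem}\label{lem:prim}
We have the following.
\begin{enumerate}
\item The primitive elements of a homogeneous quantization of $\fa$ form the module $\g[\h]$.
\item Let $B\subset\Y$ be a graded right coideal subalgebra. Suppose that, in degrees at most $k$, it is saturated and has reduction $\rU(\fb)$. Then $w\in\Y_k$ satisfies $\nabla w\in B\otimes\Y$ if and only if $w\in B_k+N_k$.
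\end{enumerate}
\end{lem}

\begin{proof}
We prove (2). The ``if'' part follows from \eqref{eq:J} and $\g^\circ\subset\fk\subset B$.

Conversely, by \eqref{eq:relprim} we may subtract an element of $B_k$ and assume that $\bar w\in\fa$. Then $\nabla w=\h c$, with $c\in B\otimes\Y$ by saturation. Thus $\delta(\bar w)=\bar c-\bar c_{21}$ vanishes in $(\fa/\fb)^{\otimes2}$. This means that $\bar w$ annihilates $[\fb^\perp,\fb^\perp]$. By Lemma~\ref{lem:GL}(1), we get $\bar w\in\fb+\fp+\g^\circ z$. After subtracting an element of $B_k+N_k$, we have $w=\h w'$. Then $\nabla w'\in B\otimes\Y$, and we conclude by induction on $k$.

The same argument in case (a) shows that a primitive element lies in $\C[\h]+\g[\h]$. This gives (1).
\end{proof}

\section{Rigidity of Yangians and twisted Yangians}\label{sec:rigid}

In this section, we show that the pair $(\hY,\hYi)$ has no filtered deformations beyond Drinfeld twists and changes of the embedding.

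\subsection{Filtered quantizations}

\begin{dfn}
A \emph{filtered quantization} of $\fa$ is a complete flat filtered bialgebra $H$, with an identification $\overline H=\widehat{\rU(\fa)}$ of filtered bialgebras, such that $\gr H$ is a homogeneous quantization of $\fa$.
\end{dfn}

By a \emph{twist} we mean an element $T\in1+\h\,\hY\otimes\hY$ such that
\begin{equation}\label{eq:twist}
T_{12}\,(\Delta\otimes\id)(T)=T_{23}\,(\id\otimes\Delta)(T).
\end{equation}
Then $(\varepsilon\otimes\id)(T)=(\id\otimes\varepsilon)(T)$ is a scalar, which one may normalize to be $1$.

\begin{thm}\label{thm:hopf}
Let $H$ be a filtered quantization of $\fa$. There are a filtered algebra isomorphism $\Phi:H\to\hY$ with $\overline{\gr\Phi}=\id$, and a twist $T$, such that
\begin{equation}\label{eq:PhiT}
(\Phi\otimes\Phi)\Delta(u)=T\,\Delta(\Phi(u))\,T^{-1}\qquad(u\in H).
\end{equation}
\end{thm}

\begin{proof}
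Put $G=\gr H$. The adjoint action of $\g\subset G_0$ on $G$ is locally finite, since each $G_k$ is an iterated extension of the modules $\rU(\fa)_j$, $j\leq k$. So Whitehead's lemmas apply to $G$ and its tensor powers.

\emph{Step 1: lifting $\g$.} Choose a linear lift $\lambda:\g\to H$ of $\g\subset\overline H$. Suppose that $[\lambda x,\lambda y]-\lambda[x,y]\in\h F^k$ for all $x,y$; this holds for $k=0$. After division by $\h$, the symbol of this expression is a Lie algebra $2$-cocycle with values in $G_k$, hence a coboundary. Correcting $\lambda$ by a map to $\h F^k$ therefore raises $k$ by one. In the limit we get a Lie subalgebra $\g\subset H$.

This subalgebra acts semisimply on each $H^{\otimes n}/F^k$. By projecting onto invariants, we can and do choose all the lifts in Steps 3 and 4 to be equivariant.

\emph{Step 2: making $\g$ primitive.} Let $Q\in1+\h H\otimes H$, and put $\Delta^Q=Q\Delta(\cdot)Q^{-1}$. Suppose that $\Delta^Q(x)-x\otimes1-1\otimes x\in\h F^k$ for all $x\in\g$; this holds for $Q=1$ and $k=0$. After division by $\h$, the symbol is a Lie algebra $1$-cocycle, hence a coboundary. So multiplying $Q$ on the left by an element of $1+\h F^k$ raises $k$. In the limit, $\g$ is primitive for $\Delta^Q$. Note that $\Delta^Q$ and $\Delta$ induce the same coproducts on $G$ and on $\overline H$.

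\emph{Step 3: restoring coassociativity.} Consider the associator
\[
1+\h\psi=Q_{23}\,(\id\otimes\Delta)(Q)\,(\Delta\otimes\id)(Q)^{-1}Q_{12}^{-1}.
\]
It conjugates $(\Delta^Q\otimes\id)\Delta^Q$ into $(\id\otimes\Delta^Q)\Delta^Q$, so $\psi$ is $\g$-invariant. It also satisfies the pentagon identity for $\Delta^Q$ \cite{Dr90}. Hence, if $\psi\in F^k$, its symbol $\psi_k$ is an invariant $3$-cocycle in case (a) of Section~\ref{sec:coh}.

Write $Q=1+\h q$. Then $\bar\psi=d\bar q$. Total antisymmetrization kills the coboundaries of a cocommutative coalgebra. So it kills $\bar\psi$, and hence $\bar\psi_k$. By \eqref{eq:HKR}, $\bar\psi_k$ is a coboundary. Lemmas~\ref{lem:GL}(2) and~\ref{lem:cobar} now give $\psi_k=df$ with $f\in(G\otimes G)_k$ invariant.

Let $\tilde f\in F^k$ be an invariant lift of $f$, and replace $Q$ by $(1-\h\tilde f)Q$. This keeps $\g$ primitive and raises $k$. In the limit, $\psi=0$. From now on we equip $H$ with the coassociative coproduct $\Delta^Q$.

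\emph{Step 4: the degree one generators.} Let $J':\g\to F^1H$ be equivariant, and suppose that
\[
\nabla J'(x)-\tfrac\h2[x\otimes1,\Omega]=\h\,e(x),\qquad e(x)\in F^k.
\]
This holds for $J'=0$ and $k=0$. Since $\g$ is primitive, $e(x)$ is a cobar $2$-cocycle of $H$. Its symbol $e_k$ is therefore an equivariant $2$-cocycle of $G$. By Lemmas~\ref{lem:GL}(3) and~\ref{lem:cobar}, there is an equivariant map $\phi:\g\to G_{k+1}$ with $\nabla\phi=-\h e_k$.

In particular $\overline{\phi(x)}$ is primitive, so it lies in $\g z^{k+1}$. Lift $\phi$ to $\tilde\phi:\g\to F^{k+1}H$ with this same reduction modulo $\h$. Then $\nabla\tilde\phi$ is divisible by $\h$, and replacing $J'$ by $J'+\tilde\phi$ raises $k$. In the limit, $J'$ satisfies \eqref{eq:J}. The symbol of $J'(x)$ reduces to an element of $\g z$ with cobracket $[x\otimes1,\Omega]$, that is, to $xz$.

\emph{Step 5: the relations.} Let $\pi:\cP\to\Y$ and $R$ be as in Lemma~\ref{lem:pres}. Formula \eqref{eq:J} defines a coproduct on $\cP$. The inclusion $\g\subset H$ and the map $J'$ define a homomorphism $\pi':\cP\to H$. Both $\pi$ and $\pi'$ respect the coproducts.

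We show that $\pi'(R_n)=0$ by induction on $n$. Let $r\in R_n$. Since $\bar r$ is a Lie element, $\nabla r=\h c$ with $c$ of degree $n-1$. We have $(\pi\otimes\pi)(c)=0$, so $c\in\ker\pi\otimes\cP+\cP\otimes\ker\pi$. By induction, $\pi'$ kills $\ker\pi$ in degrees less than $n$. Hence $\pi'(r)$ is primitive. By Lemma~\ref{lem:prim}(1) and successive approximation, the primitive elements of $H$ form $\g[[\h]]$. Since $R\cong H_2(z\g[z])$, Lemma~\ref{lem:GL}(3) gives $\pi'(R_n)=0$.

Thus $\pi'$ induces a filtered bialgebra map $\hY\to(H,\Delta^Q)$. Its associated graded map is the identity modulo $\h$, so it is an isomorphism. Let $\Phi$ be its inverse, and put $T=(\Phi\otimes\Phi)(Q)^{-1}$. Then \eqref{eq:PhiT} holds, and $\psi=0$ becomes \eqref{eq:twist}.
\end{proof}

\subsection{Moving the twist into the coideal}
Let $\gamma\in1+F^1\hY$ be group-like modulo $\h$. For a subalgebra $A\subset\hY$ and a twist $T$, put
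\[
A^\gamma=\gamma A\gamma^{-1},\qquad T^\gamma=(\gamma\otimes\gamma)\,T\,\Delta(\gamma)^{-1}.
\]
Then $T^\gamma$ is a twist, and $\gr A^\gamma=\gr A$. If $(\Phi,T)$ satisfies \eqref{eq:PhiT}, so does $(\gamma\Phi(\cdot)\gamma^{-1},T^\gamma)$.

\begin{prop}\label{prop:gauge}
Let $T$ be a twist, and let $A\subset\hY$ be a closed subalgebra with $T\Delta(A)T^{-1}\subset A\otimes\hY$. Suppose that $B=\gr A$ is a twisted Yangian of type $(\g,\theta)$. Then there is $\gamma$ as above such that
\[
\fk\subset A^\gamma,\qquad T^\gamma\in A^\gamma\otimes\hY.
\]
In particular, $\Delta(A^\gamma)\subset A^\gamma\otimes\hY$.
\end{prop}

\begin{proof}
For $k\geq1$, consider the condition
\begin{equation}\label{eq:Pk}
\fk\subset A+F^k,\quad\text{and}\quad ET\in1+F^k\ \text{ for some }E\in1+\h\,A\otimes\hY.
\end{equation}
It holds for $k=1$, with $E=1$. Assuming it for $k$, we shall find $\gamma_k\in1+F^k$ such that $(A^{\gamma_k},T^{\gamma_k})$ satisfies it for $k+1$. The infinite product $\gamma=\cdots\gamma_2\gamma_1$ then converges. It has the required properties because $A^\gamma$ is closed.

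\emph{Step 1: the obstructions.} Put $K=ET$, and let $j$ be the symbol of $K-1$ in degree $k$. It is divisible by $\h$. By \eqref{eq:twist},
\[
K_{12}\,(\Delta\otimes\id)(K)\,(\id\otimes\Delta)(K)^{-1}
=E_{12}\cdot T_{12}(\Delta\otimes\id)(E)T_{12}^{-1}\cdot T_{23}\cdot(\id\otimes\Delta)(E)^{-1}.
\]
Each of the four factors on the right lies in $A\otimes\hY\otimes\hY$. Regard $j$ as a $1$-cochain of $C(\Y)$. Taking symbols and using \eqref{eq:grtensor}, we get
\begin{equation}\label{eq:dj}
dj\in C^2(B).
\end{equation}

For $x\in\fk$, choose $\tilde x\in A\cap(x+F^k)$ depending linearly on $x$. Let $\xi(x)\in\Y_k$ be the symbol of $\tilde x-x$. The symbol of $[\tilde x,\tilde y]-\widetilde{[x,y]}\in A$ shows that $\xi$ induces a Lie algebra $1$-cocycle $\fk\to\Y_k/B_k$. The element $K\Delta(\tilde x)K^{-1}-\tilde x\otimes1-1\otimes\tilde x$ lies in $A\otimes\hY$ and in $F^k$. Its symbol gives
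\begin{equation}\label{eq:jxi}
[j,\Delta(x)]+\nabla\xi(x)\in B\otimes\Y\qquad(x\in\fk).
\end{equation}

\emph{Step 2: removing $j$.} Consider the graded $\fk$-submodule $D=B\otimes\Y+\nabla(\Y)$ of $\Y\otimes\Y$. It equals $C^1(B)+dC^0(\Y)$. Let $j_0$ be the $\fk$-invariant component of $j$. By \eqref{eq:jxi}, the class of $j$ modulo $D$ is $\fk$-invariant. So $j-j_0\in D$.

By \eqref{eq:dj} and saturation, $dj_0$ is $\h$ times an invariant $2$-cocycle of $C(B)$. Lemmas~\ref{lem:GL}(2) and~\ref{lem:cobar} give $dj_0=df_0$ for some $f_0\in C^1(B)$. Since $C(\Y)$ is exact in degree one, $j_0-f_0\in dC^0(\Y)$. Hence $j\in D$. In other words, for some $g\in\Y_k$,
\begin{equation}\label{eq:g1}
j-\nabla g\in B\otimes\Y.
\end{equation}

\emph{Step 3: removing $\xi$.} By \eqref{eq:jxi} and \eqref{eq:g1}, we have $\nabla(\xi(x)+[g,x])\in B\otimes\Y$. By Lemma~\ref{lem:prim}(2), the cocycle $x\mapsto\xi(x)+[g,x]$ takes values in $(B_k\oplus N_k)/B_k\cong N_k$. This is a finite-dimensional semisimple module without invariants over the reductive algebra $\fk$. So $H^1(\fk,N_k)=0$. Adding a suitable element of $N_k$ to $g$, we keep \eqref{eq:g1} and obtain
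\begin{equation}\label{eq:g2}
\xi(x)+[g,x]\in B\qquad(x\in\fk).
\end{equation}

\emph{Step 4: the gauge transformation.} Since $\bar j=0$, \eqref{eq:g1} and \eqref{eq:relprim} give $\bar g\in\rU(\fb)+\fa$. Subtracting an element of $B_k$ from $g$ affects neither \eqref{eq:g1} nor \eqref{eq:g2}. So we may assume that $\bar g\in\fa$. Then $\gamma_k=\exp(g)$ is group-like modulo $\h$, and $j-\nabla g=\h f$ with $f\in(B\otimes\Y)_{k-1}$.

Lift $f$ to $\tilde f\in F^{k-1}(A^{\gamma_k}\otimes\hY)$, and put
\[
E'=(1-\h\tilde f)(\gamma_k\otimes\gamma_k)E(\gamma_k\otimes\gamma_k)^{-1}\in 1+\h\,A^{\gamma_k}\otimes\hY.
\]
The symbol of $E'T^{\gamma_k}-1$ in degree $k$ is $-\h f+j-\nabla g=0$. The symbol of $\gamma_k\tilde x\gamma_k^{-1}-x$ is $\xi(x)+[g,x]$, which lies in $B$ by \eqref{eq:g2}. So $x\in A^{\gamma_k}+F^{k+1}$. This proves \eqref{eq:Pk} for $k+1$.
\end{proof}

\subsection{Coideal subalgebras of the completed Yangian}
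We fix an equivariant lift $\beta:V\to\Yi$, chosen factor by factor, as follows. By \eqref{eq:b} and Lemma~\ref{lem:prim}(2), for $y\in\fp$ there is a unique $\beta(yz)\in\Yi\cap(b(y)+\h\fp)$. On a factor of kind (II), we take any equivariant lift. The degree one component of such a factor lies in $\h\rU(\g^\circ)$. Hence
\begin{equation}\label{eq:beta}
\nabla\beta(yz)=-\h[1\otimes y,\Omega_\fk],\qquad\nabla\beta(xz^2)\in\rU(\g^\circ)[\h]\otimes\Y\qquad(y\in\fp,\ x\in\g^\circ).
\end{equation}

Let $\zeta\in\fz[[\h]]$. Define a character $\cP\to\C[[\h]]$ by $x\mapsto(\zeta,x)$ on $\fk$ and by zero on $V$. By Lemma~\ref{lem:GL}(2) we have $R=[\fk,R]$, so this character kills $R$. By Lemma~\ref{lem:pres}, it induces a filtered character $\chi_\zeta$ of $\hYi$. Following \cite{Lu26}, we define the \emph{central translation}
\[
\iota_\zeta=(\chi_\zeta\otimes\id)\Delta:\hYi\longrightarrow\hY.
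\]
It is a filtered algebra map, and $\Delta\iota_\zeta=(\iota_\zeta\otimes\id)\Delta$. The map $\overline{\gr\iota_\zeta}$ is the automorphism of $\rU(\fb)$ which fixes $\fn$ and sends $x\in\fk$ to $x+(\bar\zeta,x)$. Hence $\iota_\zeta$ is a filtered isomorphism onto a closed subalgebra. For $\zeta=0$ it is the inclusion.

\begin{prop}\label{prop:strict}
Let $A\subset\hY$ be a closed right coideal subalgebra containing $\fk$, such that $\gr A$ is a twisted Yangian of type $(\g,\theta)$. Then $A=\sigma_a\iota_\zeta(\hYi)$ for some $a\in\End_\g(\g)[[\h]]$ and $\zeta\in\fz[[\h]]$.
\end{prop}

\begin{proof}
Let $w\in F^n\hY$ satisfy $\nabla w\in A\otimes\hY$. By Lemma~\ref{lem:prim}(2) and successive approximation, $w\in F^nA\oplus F^n\widehat N$. By \eqref{eq:beta}, this applies to $w=\beta(v)$ for $v\in V$. The component in $\widehat N$ depends $\fk$-equivariantly on $v$. By Lemma~\ref{lem:GL}(1), there are therefore $a$ and $\zeta$ such that
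\[
\beta(yz)+\h\big(a(y)+[\zeta,y]\big)\in A,\qquad\beta(xz^2)+2\h J(a(x))\in A\qquad(y\in\fp,\ x\in\g^\circ).
\]

The first element equals $\sigma_a\iota_\zeta\beta(yz)$, by \eqref{eq:beta}. The second is congruent to $\sigma_a\iota_\zeta\beta(xz^2)$ modulo $\rU(\g^\circ)[[\h]]\subset A$. Indeed, on a factor of kind (II), $\chi_\zeta$ is the counit. On that factor, $\sigma_a$ is the specialization at $s=\h a$ of the graded map $J(x)\mapsto J(x)+sx$, which reduces to $z\mapsto z+s$. So in the image of $\beta(xz^2)$, the coefficient of $s$ lies in $2J(x)+\h\rU(\g^\circ)$, and that of $s^2$ lies in $\rU(\g^\circ)$.

Thus $\sigma_a\iota_\zeta$ maps the generators of $\Yi$, and hence all of $\hYi$, into $A$. The associated graded map $\Yi\to\gr A$ is bijective modulo $\h$, hence bijective.
\end{proof}

\section{Completions of affine $\imath$quantum groups}\label{sec:affine}

In this section, we check that affine $\imath$quantum groups satisfy the hypotheses of Section~\ref{sec:rigid}, and we deduce Theorems~\ref{th:A} and~\ref{th:B}. From now on $\g$ is simple, and the preceding sections are applied to $\g_S$.

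\subsection{Affine $\imath$quantum groups}
Fix a diagram automorphism of $\g$ of order $r\in\{1,2,3\}$, and let $\fL\subset\g[t^{\pm1}]$ be the corresponding loop algebra. It is a perfect Lie algebra over $\cO=\C[t^{\pm r}]$. We identify the points of $\operatorname{Spec}\cO$ with $\C^\times$ through the value of $t^r$.

Let $\U$ be the $\h$-adic Drinfeld--Jimbo algebra of the derived affine Kac--Moody algebra, modulo the canonical central element. It is a topologically free Hopf algebra with $\overline\U=\rU(\fL)$. Its cobracket is
\begin{equation}\label{eq:trig}
x\mapsto\big[x(t_1)\otimes1+1\otimes x(t_2),\mathsf r(t_1/t_2)\big],
\end{equation}
where $\mathsf r$ is the standard trigonometric $r$-matrix \cite{BD82,Dr87}. The function $\mathsf r(t)$ is regular for $t^r\neq1$, and $\mathsf r(e^z)=\Omega/z+O(1)$ for a suitable normalization of the form on $\g$. We use this normalization; changing it only rescales $J$.

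Let $\omega$ be an involution of $\fL$ \emph{of the second kind}. This means that $\omega$ is semilinear over an involution $t^r\mapsto\mu t^{-r}$ of $\cO$, with $\mu\in\C^\times$. The fixed points are $p_\pm=\pm\sqrt\mu$.

\begin{dfn}\label{def:Ui}
An \emph{affine $\imath$quantum group} is an $\h$-adically closed saturated subalgebra $\Ui\subset\U$ such that $\Delta(\Ui)\subset\Ui\otimes\U$ and $\overline{\Ui}=\rU(\fL^\omega)$.
\end{dfn}

\begin{rem}
This covers Kolb's right coideal subalgebras $B_{\mathbf c,\mathbf s}$ for all admissible pairs of affine type and all specializable parameters. Indeed, by \cite[Thm.~10.8]{Ko14}, the intersection of $B_{\mathbf c,\mathbf s}$ with the integral form specializes at $q=1$ to the enveloping algebra of the fixed point subalgebra of the derived Kac--Moody algebra. The involution negates the central element, so this subalgebra maps isomorphically onto $\fL^\omega$. One takes for $\Ui$ the $\h$-adic closure of the image of that intersection in $\U$.
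\end{rem}

Let $S\subset\C^\times$ be finite, nonempty and $\omega$-stable. For $p\in S$, choose $t_p$ with $t_p^r=p$. The substitutions $t=t_pe^z$ define a map $\fL\to\g_S[[z]]$ with dense image. Let
\[
\fL_n=\prod_{p\in S}(t^r-p)^n\,\fL,\qquad\fL_n^\omega=\fL_n\cap\fL^\omega.
\]
Then $\gr\fL=\g_S[z]$. The involution $\omega$ induces an isometric involution $\theta_S$ of $\fL/\fL_1=\g_S$. Since $\omega$ sends $z$ to $-z$, it acts on $\gr\fL$ by $\check\theta_S$. The irreducible factors of $(\g_S,\theta_S)$ correspond to the orbits in $S$. A fixed point $p$ gives a factor $(\g,\theta_p)$, and an orbit of size two gives a factor of kind (III). So \eqref{eq:YS} is a twisted Yangian of type $(\g_S,\theta_S)$. The symbols $\fk,\fp,\fb,\fn,N,\Y$ now refer to this pair.

Let $\kappa_n\subset\rU(\fL)$ be the span of the products $x_1\cdots x_l$ with $x_i\in\fL_{n_i}$ and $\sum n_i\geq n$. Define $\kappa_n^\imath\subset\rU(\fL^\omega)$ in the same way. By the PBW theorem, the associated graded algebras are $\rU(\g_S[z])$ and $\rU(\fb)$, and $\kappa^\imath_n=\kappa_n\cap\rU(\fL^\omega)$. Since $\fL$ is perfect, $\kappa_n=\kappa_1^n$.

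Let $F^1\U$ be the preimage of $\kappa_1$, and put
\[
F^n\U=(F^1\U)^n,\qquad F^n\Ui=\Ui\cap F^n\U.
\]
Finally, $\cO^\omega$ is a polynomial ring in one variable. We fix $s\in\cO^\omega$ with zero set $S$.

\subsection{Flatness of the filtrations}
For a single point, the next statement is essentially known \cite{GM12,GTL13}.

\begin{prop}\label{prop:ambient}
The filtered algebra $\U$ is flat, and $\hU_S$ is a filtered quantization of $\g_S[z]$.
\end{prop}

\begin{proof}
For each $p\in S$, we first find a complete flat filtered algebra $E_p$ and a homomorphism $\pi_p:\U\to E_p$ with two properties. The reduction $\bar\pi_p$ should send $(t^r-p)\fL$ into $F^1$, and it should induce an injection $\g[z]\to\gr\overline{E_p}$.

Let $r=1$. By \cite[\S\S4, 6]{GTL13}, there is a homomorphism $\U\to\hY(\g)$ whose reduction is induced by $t\mapsto e^z$. We compose it with the automorphism of $\U$ lifting $t\mapsto pt$.

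Let $r>1$. Then $\U$ has a module $M$, free over $\C[[\h]]$ and with nontrivial reduction, whose rank is the least dimension of a nontrivial $\g$-module. These are the vector representations of \cite{Ji86}, and the modules of ranks $27$ and $8$ for $E_6^{(2)}$ and $D_4^{(3)}$ \cite{BFKL06}. Simple finite-dimensional $\fL$-modules are tensor products of evaluation modules \cite{NSS12}. By its dimension, $\overline M$ is therefore an evaluation module at a single point. Composing with a loop rotation $t\mapsto ce^zt$, for a suitable $c\in\C^\times$, gives $\pi_p$. Here $E_p=\End(M)[[z]]$, with the $(\h,z)$-adic filtration.

Put $E=\prod_pE_p$ and $\pi=(\pi_p)_p$. For $k\geq0$, let $\pi^{(k)}:\U\to E^{\otimes k}$ be the composite of the iterated coproduct with $\pi^{\otimes k}$. It preserves $F^1$, and hence every $F^n$. The common kernel of the induced maps $\rU(\g_S[z])\to(\gr\overline E)^{\otimes k}$ is a coideal without nonzero primitive elements. It is therefore zero.

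Let $I^n$ be the set of $u\in\U$ such that $\pi^{(k)}(u)\in F^n$ for all $k$. We have just shown that $F^n\U\subset I^n$, and that both have reduction $\kappa_n$. Since $E^{\otimes k}$ is flat, $I^n\cap\h\U=\h I^{n-1}$. Thus $I^n=F^n\U+\h I^{n-1}$, and $I^n=F^n\U$ by induction. This proves flatness.

It follows that $\hU_S/\h\hU_S$ is the completion of $\rU(\fL)$, which is $\widehat{\rU(\g_S[z])}$. The coproduct preserves $F^1$, so it is filtered. Only the polar part $\Omega/(z_1-z_2)$ of the $r$-matrix in \eqref{eq:trig} lowers the filtration degree. Hence the cobracket of $\gr\U$ is \eqref{eq:delta}.
\end{proof}

By Theorem~\ref{thm:hopf}, we may now identify $\gr\U$ with $\Y$. The next statement requires an argument because $\fL^\omega_n$ need not be spanned by commutators, even for large $n$. For instance, $\fL^\omega$ may have a nonzero character supported at a fixed point outside $S$.

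\begin{prop}\label{prop:degen}
The subalgebra $B=\gr\Ui\subset\Y$ is a twisted Yangian of type $(\g_S,\theta_S)$.
\end{prop}

\begin{proof}
By \eqref{eq:grtensor}, $B$ is a graded right coideal subalgebra. We prove by induction on $n$ that
\begin{equation}\label{eq:onto}
\text{the reduction map }F^n\Ui\to\kappa_n^\imath\text{ is onto.}
\end{equation}
This is clear for $n=0,1$. Assume it for all indices up to $n$, where $n\geq1$.

We first claim that $B$ is saturated, with reduction $\rU(\fb)$, in each degree $m<n$. The second assertion is immediate from \eqref{eq:onto}. For the first, let the symbol of $a\in F^m\Ui$ be divisible by $\h$. Then $\bar a\in\kappa^\imath_{m+1}$. So $a=a'+\h a''$ with $a'\in F^{m+1}\Ui$ and $a''\in\Ui$, and $a''\in F^{m-1}$ by flatness. This proves the claim. It also shows that \eqref{eq:onto} for all $n$ implies the proposition.

It remains to lift each $u\in\fL^\omega_{n+1}$ to $F^{n+1}\Ui$. Choose lifts $a\in F^n\Ui$ and $a_1\in F^{n+1}\U$ of $u$. Then $a=a_1+\h w$ with $w\in F^{n-1}\U$. Let
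\[
o(u)\in\Y_{n-1}/B_{n-1}
\]
be the class of the symbol of $w$. It does not depend on the choices, and it vanishes exactly when the desired lift exists. The map $o$ is linear. It is $\fL^\omega$-equivariant, where $\fL^\omega$ acts on the target through $\fk$. By the induction hypothesis, $o$ vanishes on
\[
\mathfrak c=\sum_{i=1}^n[\fL_i^\omega,\fL^\omega_{n+1-i}].
\]

Since $u$ is primitive, $\nabla a=\h c$ with $c\in\Ui\otimes\U$, and $\nabla a_1=\h c_1$ with $c_1\in F^n$. Hence the symbol of $\nabla w=c-c_1$ in degree $n-1$ lies in $B\otimes\Y$. By the claim and Lemma~\ref{lem:prim}(2), $o$ takes values in the image of $N_{n-1}$.

Now $[\fL^\omega,s\fL_n^\omega]=[s\fL^\omega,\fL_n^\omega]\subset\mathfrak c$. So $o(s\fL^\omega_n)$ consists of $\fk$-invariants, and it vanishes because $N^\fk=0$. In particular, $o(\fL^\omega_m)=0$ for large $m$. Since $\fn$ is generated in degrees at most two, we have
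\[
\fL^\omega_m\subset\mathfrak c+\fL^\omega_{m+1}\qquad\text{for }m\geq\max(3,n+1).
\]
Thus $o=0$ if $n\geq2$. If $n=1$, then $o$ factors through a $\fk$-map from $H_1(\fn)_2=\g^\circ z^2$ to $N_0=\fp$. This map is zero by Lemma~\ref{lem:GL}(1).
\end{proof}

\subsection{The isomorphism}

\begin{thm}\label{thm:main}
Let $\Ui$ be an affine $\imath$quantum group, and let $S$ be finite, nonempty and $\omega$-stable. There are a filtered algebra isomorphism $\Phi:\hU_S\to\hY(\g_S)$ with $\overline{\gr\Phi}=\id$, a twist $T$, and an element $\zeta\in\fz[[\h]]$, such that \eqref{eq:PhiT} holds and
\[
\Phi(\hUi_S)=\iota_\zeta(\hYi_S),\qquad T\in\iota_\zeta(\hYi_S)\otimes\hY(\g_S).
\]
In particular, $\iota_\zeta^{-1}\Phi:\hUi_S\to\hYi_S$ is an isomorphism of filtered algebras.
\end{thm}

\begin{proof}
Proposition~\ref{prop:ambient} and Theorem~\ref{thm:hopf} give a pair $(\Phi,T)$ satisfying \eqref{eq:PhiT}. The algebra $\hUi_S$ is the closure of the image of $\Ui$ in $\hU_S$. By Proposition~\ref{prop:degen}, $A=\Phi(\hUi_S)$ satisfies the hypotheses of Proposition~\ref{prop:gauge}.

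After a gauge transformation, we may thus assume that $\fk\subset A$, that $T\in A\otimes\hY$, and that $\Delta(A)\subset A\otimes\hY$. By Proposition~\ref{prop:strict}, $A=\sigma_a\iota_\zeta(\hYi_S)$. Finally, replace $\Phi$ by $\sigma_a^{-1}\Phi$ and $T$ by $(\sigma_a^{-1}\otimes\sigma_a^{-1})(T)$.
\end{proof}

\begin{cor}\label{cor:onepoint}
For $p\in\{p_\pm\}$ and $S=\{p\}$, we have $\hUi_S\cong\hYi(\g,\theta_p)$ and $\gr\Ui\cong\Yi(\g,\theta_p)$.
\end{cor}

\begin{rem}\label{rem:qs}
Consider an untwisted quasi-split Satake diagram whose involution fixes the affine node. Then $\omega$ preserves the constant loops $\g\subset\fL$ and restricts to the quasi-split involution $\omega_0$ of $\g$. Hence $\theta_{p_\pm}=\omega_0$. By \cite[Thm.~3.4]{HL26}, Corollary~\ref{cor:onepoint} then applies to the algebras of \cite[Def.~3.1]{LZ24} in all types AIII$_n$, DII$_n$, EII$_6$, with no condition on the parity of $n$.
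\end{rem}

\section{Representations and other filtrations}\label{sec:app}

In this section, $S$ contains both fixed points. The filtration of $\Ui$ is then generated in low degrees.

\begin{lem}\label{lem:gen}
We have $F^m\Ui=\sum_{0<i<m}F^i\Ui\cdot F^{m-i}\Ui$ for $m\geq3$. The same holds for $m=2$ if neither of $\theta_{p_\pm}$ is the identity.
\end{lem}

\begin{proof}
The quotient $Q=\fL^\omega_m/\sum_{0<i<m}[\fL^\omega_i,\fL^\omega_{m-i}]$ is a finitely generated $\cO^\omega$-module. By Lemma~\ref{lem:GL}(1), $\fn$ has no generators in degrees at least $m$. So $Q$ is spanned by the image of $\fL^\omega_l$ for every $l\geq m$, and hence $Q=sQ$.

At a point of $\operatorname{Spec}\cO^\omega$ where $s\neq0$, all the $\fL^\omega_i$ have the same fiber. It is isomorphic to $\g$, and so it is perfect. Thus every fiber of $Q$ vanishes, and $Q=0$.

By \eqref{eq:onto}, the two sides of the asserted equality therefore have the same reduction. The right side contains $\h F^{m-1}\Ui=F^m\Ui\cap\h\Ui$, so they are equal.
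\end{proof}

\subsection{Representations of finite rank}
Call a module \emph{finite} if it is free of finite rank over $\C[[\h]]$ and the action is $\C[[\h]]$-linear. Let $\mathrm{Rep}_S\,\Ui$ be the category of finite $\Ui$-modules $M$ such that $\fL_1^\omega$ kills the composition factors of $\overline M$. Let $\mathrm{Rep}_0\,\Yi_S$ be the category of finite $\Yi_S$-modules $M$ such that $\fn$ kills the composition factors of $\overline M$.

\begin{thm}\label{thm:rep}
We have the following statements.
\begin{enumerate}
\item Theorem~\ref{thm:main} gives an isomorphism of categories $\mathrm{Rep}_S\,\Ui\cong\mathrm{Rep}_0\,\Yi_S$. It preserves the underlying $\C[[\h]]$-modules and their submodules.
\item Every finite $\Ui$-module belongs to $\mathrm{Rep}_S\,\Ui$ for some $S$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) A finite module lies in either category exactly when a power of $F^1$ maps $M$ into $\h M$. In both algebras $F^{2n}\subset(F^1)^n$, by Lemmas~\ref{lem:gen} and~\ref{lem:pres}. So the condition says that, for each $l$, we have $F^nM\subset\h^lM$ for large $n$. Both categories are thus the category of finite continuous modules over $\hUi_S\cong\hYi_S$. The submodules agree, because every $\C[[\h]]$-submodule of $M$ is closed.

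(2) The kernel $\mathfrak i$ of $\fL^\omega\to\End(\overline M)$ is a nonzero ideal. The ideal $[\fL^\omega,\mathfrak i]\subset\mathfrak i$ is an $\cO^\omega$-submodule. Over the fraction field of $\cO^\omega$, the algebra $\fL^\omega$ becomes a form of $\g$, and hence simple. So $[\fL^\omega,\mathfrak i]$ has full rank, and it contains $f\fL^\omega$ for some nonzero $f\in\cO^\omega$.

Let $S$ consist of $p_\pm$ and the zeros of $f$. Then $\overline M$ is a module over $\mathfrak q=\fL^\omega/\fL^\omega_m$ for some $m$. Lemma~\ref{lem:GL}(2) gives $[\fb,\fn]=\fn$. Hence the nilpotent ideal $\mathfrak r=\fL_1^\omega/\fL^\omega_m$ satisfies $[\mathfrak q,\mathfrak r]=\mathfrak r$. By Lie's theorem, $\mathfrak r$ kills every finite-dimensional simple $\mathfrak q$-module.
\end{proof}

\begin{rem}
Let $L$ be a finite-dimensional module over $\Yi_S/(\h-1)$. Let an element of degree $n$ act on $L[[\h]]$ by $\h^n$ times its action on $L$. This gives an object of $\mathrm{Rep}_0\,\Yi_S$, and hence a $\Ui$-module. If $L$ is simple, then $L((\h))$ is simple over $\Ui[\h^{-1}]$, by Burnside's theorem and Theorem~\ref{thm:rep}(1).
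\end{rem}

\subsection{Independence of the filtration}

\begin{cor}\label{cor:K}
Suppose that neither of $\theta_{p_\pm}$ is the identity, and let $p\in\{p_\pm\}$. Let $(\mathbf K_n)$ be any flat algebra filtration of $\Ui$ whose reduction is the filtration $(\kappa^\imath_n)$ attached to $\{p\}$. Then the completion $\hUi_{\mathbf K}$ is isomorphic to $\hYi(\g,\theta_p)$ as a filtered algebra.
\end{cor}

\begin{proof}
Take $S=\{p_+,p_-\}$. Then $F^1\Ui\subset\mathbf K_1$, so $F^n\Ui\subset\mathbf K_n$ by Lemma~\ref{lem:gen}. Theorem~\ref{thm:main} gives filtered homomorphisms
\[
\hYi(\g,\theta_p)\longrightarrow\hYi_S\xrightarrow{\ \Phi^{-1}\iota_\zeta\ }\hUi_S\longrightarrow\hUi_{\mathbf K}.
\]
Modulo $\h$, the associated graded map of the composite is the automorphism of $\rU(\g[z]^{\check\theta_p})$ given by translation by a character. Since $(\mathbf K_n)$ is flat, the composite is an isomorphism.
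\end{proof}

The filtration of \cite[\S4.3]{LZ24}, extended $\h$-adically, has the required reduction by its construction. It is flat by \cite[Thm.~A]{LZ24} and the PBW theorem proved there. So Corollary~\ref{cor:K} upgrades that theorem to an isomorphism of completions for its original filtration.

\end{document}
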